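# Adequate sets on arbitrary cardinals, and arbitrarily long chains modulo finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Krueger's method of adequate sets from countable models on $\omega_2$ to models of any regular size $\kappa$ on arbitrarily large cardinals $\lambda$. We use it to force, preserving cofinalities, that a given structure of size $\lambda$ has $\kappa^+$ self-maps with ranges of size at most $\kappa$, such that each true statement is preserved by all but fewer than $\kappa$ of them. In particular, ${}^{\omega_1}\omega_1$ and $\mathcal P(\omega_1)$ can contain strong chains modulo finite of any prescribed length. The previous records were $\omega_2$ and $\omega_3$. We also answer a problem of Shelah for every regular $\kappa$.

## 1. Introduction

### Previous results

Krueger [10] assumes $2^{\omega_1}=\omega_2$ and a thin stationary subset of $[\omega_2]^\omega$. He shows that finite *adequate* sets of countable subsets of $\omega_2$ can be amalgamated over elementary submodels of size $\omega$ and $\omega_1$. The resulting poset is strongly proper on a stationary set and $\omega_2$-c.c. His applications add objects of size $\omega_2$ that can also be added by classical methods.

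Countable side conditions with the $\omega_2$-c.c. are also available on larger cardinals. Examples are Todorčević's matrices of models [14] and the recent side condition principle of Jakob and Krueger [7], which is used to add arbitrarily many Baumgartner clubs.

A standard test for such methods is the strong chain problem. Let $\kappa\le\nu$ be infinite cardinals.

- A *$\kappa$-strong chain of functions on $\nu$* is a sequence of functions $f_\alpha:\nu\to\nu$ such that $|\{\xi:f_\alpha(\xi)\ge f_\beta(\xi)\}|<\kappa$ whenever $\alpha<\beta$.
- A *$\kappa$-strong chain of subsets of $\nu$* is a sequence of sets $X_\alpha\subseteq\nu$ such that $|X_\alpha\setminus X_\beta|<\kappa$ and $|X_\beta\setminus X_\alpha|=\nu$ whenever $\alpha<\beta$.

"Strong" means $\omega$-strong. The best results known to me are the following.

- Koszmider forced strong chains of length $\omega_2$, first of subsets of $\omega_1$ [8] and then of functions on $\omega_1$ [9]. Veličković and Venturi [16] reproved the latter with side conditions of two types.
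- Asperó and Gallart [1] forced a strong chain of subsets of $\omega_1$ of length $\omega_3$. Such a chain had been announced by Irrgang [6]. For functions the record is still $\omega_2$. Inamdar [5] lists the existence of longer chains as an open problem.
- Zapletal [17] forced arbitrarily many functions $\omega_1\to\omega$, any two of which agree only finitely often.
- Shelah [13, Theorem 4] proved in ZFC that there is no $\kappa$-strong chain of functions on $\kappa^{++}$ of length $\kappa^{+++}$. He asked whether there can be a $\kappa$-strong chain of functions on $\kappa^+$ of length $\kappa^{++}$ [13, Problem 3]. Koszmider's theorem is the case $\kappa=\omega$.

### New results

We use two hypotheses.

**(H1)** $\kappa$ is an infinite regular cardinal, $\kappa^{<\kappa}=\kappa$, $2^\kappa=\kappa^+$, and $\lambda=\lambda^\kappa\ge\kappa^{++}$.

**(H2)** For every cardinal $\mu$ with $\kappa<\mu<\lambda$ and $\operatorname{cf}\mu=\kappa$, we have $\mu^\kappa=\mu^+$ and $\square_\mu$.

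For $\kappa=\omega$ and $\lambda=\omega_n$ with $2\le n<\omega$, these amount to CH alone. In $L$ they hold for all regular $\kappa$ and all regular $\lambda\ge\kappa^{++}$.

A set is *small* if it has size $<\kappa$. Call a poset *(strongly) $\kappa$-proper* if the following holds for large regular $\chi$ and some parameter $z$. Whenever $Q\prec H(\chi)$ has size $\kappa$, includes $\kappa\cup\{z\}$, and is closed under small sequences, every condition in $Q$ has a (strongly) $Q$-generic extension. For $\kappa=\omega$ this is ordinary (strong) properness.

**Theorem A.** Assume (H1) and (H2). The poset of small adequate subsets of $[\lambda]^\kappa$ (Definition 3.1), ordered by reverse inclusion, is ${<}\kappa$-directed closed, strongly $\kappa$-proper and $\kappa^{++}$-c.c.

The main result is that these side conditions support a very general working part.

**Theorem B.** Assume (H1) and (H2). Let $\mathfrak A$ be a structure with universe $\lambda$ in a language of size at most $\kappa$. There is a ${<}\kappa$-directed closed, $\kappa$-proper, $\kappa^{++}$-c.c. poset of size $\lambda$, which therefore preserves cofinalities, that adds maps $g_\xi:\lambda\to\lambda$ and points $c_\xi\in\lambda$, for $\xi<\kappa^+$, such that:

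1. each $g_\xi$ has range of size at most $\kappa$;
2. if $\mathfrak A\models\varphi(\alpha_1,\dots,\alpha_n)$, then $\mathfrak A\models\varphi(g_\xi(\alpha_1),\dots,g_\xi(\alpha_n))$ for all but fewer than $\kappa$ many $\xi$;
3. for each $\alpha<\lambda$, we have $g_\xi(\alpha)=c_\xi$ for $\kappa^+$ many $\xi$.

**Corollary C.** Assume (H1) and (H2), and let $\mathbb B$ be a Boolean algebra of size at most $\lambda$. Some poset as in Theorem B forces the following.

1. There is a $\kappa$-strong chain of functions on $\kappa^+$ of length $\lambda$.
2. $\mathbb B$ embeds into $\mathcal P(\kappa^+)/[\kappa^+]^{<\kappa}$, with every nonzero element represented by a set of size $\kappa^+$.
3. There is a $\kappa$-strong chain of subsets of $\kappa^+$ of length $\lambda$.

So CH suffices to force strong chains on $\omega_1$ of length $\omega_n$, of both kinds and for any $n$, by a proper $\omega_2$-c.c. poset. Over $L$ every length is possible. Shelah's problem has a positive answer for every regular $\kappa$, again with arbitrary length. By Shelah's theorem, the index set $\kappa^+$ in Theorem B cannot be replaced by $\kappa^{++}$.

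There is also a positive answer at a singular cardinal.

**Corollary D.** Let $\kappa$ be supercompact and $2\le n<\omega$. In some forcing extension, $\kappa$ is a singular cardinal and there is a $\kappa$-strong chain of functions on $\kappa^+$ of length $\kappa^{+n}$.

### Scope and credit

For $\kappa=\omega$, Theorem A removes from Krueger's theorem the restriction to $\omega_2$ and the assumption $2^{\omega_1}=\omega_2$. It uses CH, which is stronger than his thinness assumption. The mere existence of strongly proper $\omega_2$-c.c. side conditions on large cardinals is not new, and I have not compared Definition 3.1 in detail with the principle of [7]. The main claims of novelty are Theorem B and its corollaries.

Several ideas are borrowed.

- Amalgamating a condition with a reflected copy is Todorčević's method. Strong genericity is due to Mitchell [12].
- Section 3 follows the plan of [10], with comparison points replaced by comparison sets.
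- The idea that coordinate $\xi$ should behave correctly on each model of height at most $\xi$ comes from [9, 16].
- Lemma 2.1 is a variant of the construction of cofinal Kurepa families (see [15, 2]). It uses a Jensen-style matrix as in [3].

Two further ingredients give Theorem B. Each model in a condition knows how all the lower models overlap (Lemma 5.1). This lets us reflect twice in the properness proof, first the lower models and then the whole condition.

## 2. Few traces

Assume (H1) and (H2) through Section 5. Fix a regular $\theta>2^\lambda$ and a well-ordering $\lhd$ of $H(\theta)$. Let $\mathcal R$ be the set of all $R\prec(H(\theta),\in,\lhd)$ such that
$$\kappa\cup\{\kappa,\lambda\}\subseteq R\quad\text{and}\quad[R\cap\lambda]^{\le\kappa}\subseteq R .$$
Put $\mathcal K=\{R\cap\lambda:R\in\mathcal R\}$.

**Lemma 2.1.** For every $x\in[\lambda]^{\le\kappa}$, the set of traces $\{x\cap K:K\in\mathcal K\}$ has size at most $\kappa$.

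*Proof.* We prove this for $x\subseteq\mu$, by induction on cardinals $\mu\le\lambda$. If $\mu\le\kappa$, the only trace is $x$. So let $\mu>\kappa$ and $x\in[\mu]^{\le\kappa}$. The induction hypothesis gives:

$(\dagger)$ If $B\subseteq\lambda$ and $|B|<\mu$, then $\{x\cap B\cap R: B\in R\in\mathcal R\}$ has size at most $\kappa$.

Indeed, the $\lhd$-least bijection $f:|B|\to B$ belongs to every such $R$, and $x\cap B\cap R=f[f^{-1}[x]\cap R]$.

Note that $y=x\cap R$ always belongs to $R$. If $y$ is bounded in $\mu$, then $\gamma=\sup\{\alpha+1:\alpha\in y\}$ is less than $\mu$ and belongs to $R$. The ordinal $\gamma$ is determined by the initial segment $x\cap\gamma$ of $x$, so it has at most $\kappa$ possible values. By $(\dagger)$ there are at most $\kappa$ bounded traces. This settles the case $\operatorname{cf}\mu>\kappa$.

If $\operatorname{cf}\mu<\kappa$, a trace is determined by its restrictions to a fixed cofinal set of $\operatorname{cf}\mu$ many smaller cardinals. So there are at most $\kappa^{<\kappa}=\kappa$ traces.

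Suppose $\operatorname{cf}\mu=\kappa$. Then $\mu<\lambda$, so (H2) applies. We claim that there are sets $B^\beta_i\subseteq\mu$ of size $<\mu$, for $\beta<\mu^+$ and $i<\kappa$, such that the families $I_\beta=\bigcup_{i<\kappa}[B_i^\beta]^{\le\kappa}$ satisfy:

- $I_\beta$ increases with $\beta$, and $\bigcup_\beta I_\beta=[\mu]^{\le\kappa}$;
- $I_\beta=\bigcup_{\gamma<\beta}I_\gamma$ whenever $\operatorname{cf}\beta>\kappa$.

To see this, fix an increasing sequence of cardinals $\mu_i\ge\kappa$ ($i<\kappa$) cofinal in $\mu$, an enumeration $\langle y_\beta:\beta<\mu^+\rangle$ of $[\mu]^{\le\kappa}$, and a $\square_\mu$-sequence $\langle C_\beta\rangle$. Put $B_i^0=\emptyset$ and $B_i^{\beta+1}=B_i^\beta\cup y_\beta$. For limit $\beta$ put
$$B_i^\beta=\bigcup\{B_i^\alpha:\alpha\in C_\beta,\ \operatorname{otp}(C_\beta\cap\alpha)<\mu_i\}.$$
By induction, $|B_i^\beta|\le\mu_i$ and $B_i^\beta$ increases with $i$. For $\alpha\in C_\beta$ we have $B_i^\alpha\subseteq B_i^\beta$ for all large $i$, and the first property follows. If $\operatorname{cf}\beta>\kappa$ and $y\in[B_i^\beta]^{\le\kappa}$, coherence gives $y\subseteq B_i^\gamma$ for every sufficiently large limit point $\gamma<\beta$ of $C_\beta$. This proves the claim.

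Take the $\lhd$-least matrix as in the claim. Let $r(y)$ be the least $\beta$ with $y\in I_\beta$, and let $Z=\{r(y):y\subseteq x\}$.

Then $|Z|\le\kappa$. Otherwise let $\beta<\mu^+$ be the supremum of the first $\kappa^+$ elements of $Z$. Since $\operatorname{cf}\beta=\kappa^+$, the sets $x\cap B_i^\beta$ ($i<\kappa$) all lie in a single $I_\gamma$ with $\gamma<\beta$. So every subset of $x$ in $I_\beta$ is in $I_\gamma$. This contradicts the choice of $\beta$.

Now suppose $y=x\cap R$ is unbounded in $\mu$. Then $\mu=\sup y\in R$, so the matrix and $\beta=r(y)$ belong to $R$. For some $i<\kappa$ we have $y\subseteq B_i^\beta\in R$. There are at most $\kappa$ pairs $(\beta,i)\in Z\times\kappa$, so $(\dagger)$ finishes the proof. ∎

## 3. Adequate sets

Fix a structure $\mathfrak A$ as in Theorem B. For Theorem A alone, its language may be empty. Code formulas by finite sequences of ordinals below $\kappa$.

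For a set of ordinals $x$, let $e_x:\operatorname{otp}(x)\to x$ be the increasing enumeration. For $h\in{}^{<\kappa^+}\lambda$ put
$$\operatorname{tp}(h)=\{(\varphi,i_1,\dots,i_n):\mathfrak A\models\varphi(h(i_1),\dots,h(i_n))\}\in H(\kappa^+).$$
A partial map from $\lambda$ to $\lambda$ is *elementary* if it preserves all formulas of $\mathfrak A$.

There are at most $\kappa^+$ types $\operatorname{tp}(e_x)$ with $x\in[\lambda]^{\le\kappa}$. Choose one $x$ of each type. The union of the chosen sets has size at most $\kappa^+$. Replacing $\mathfrak A$ by an isomorphic copy, we may therefore assume:

$(*)$ Every $x\in[\lambda]^{\le\kappa}$ has an elementary map into $\kappa^+$.

### Models and comparison sets

Let $\mathfrak H$ be $(H(\theta),\in,\lhd)$ with constants for $\kappa,\lambda,\mathcal K,\mathfrak A$. Let $\operatorname{Sk}(X)$ be the definable closure of $X$ in $\mathfrak H$, which is an elementary substructure. Call $X\subseteq\lambda$ *closed* if $\kappa\subseteq X=\operatorname{Sk}(X)\cap\lambda$. Put
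$$U=[\lambda]^{\le\kappa}\cup{}^{<\kappa^+}\lambda\cup H(\kappa^+).$$
There are bijections $U\to\lambda$ and $H(\kappa^+)\to\kappa^+$ definable in $\mathfrak H$. Hence the following hold for closed $X,Y$.

**(F1)** Every member of $\operatorname{Sk}(X)$ of size at most $\kappa$ is a subset of $\operatorname{Sk}(X)$. In particular, the *height* $\delta_X=X\cap\kappa^+$ is an ordinal.

**(F2)** $X\cap Y$ is closed, and $\operatorname{Sk}(X\cap Y)\cap U=\operatorname{Sk}(X)\cap\operatorname{Sk}(Y)\cap U$.

**(F3)** If $\delta_X\le\delta_Y$, then $\operatorname{Sk}(X)\cap H(\kappa^+)\subseteq\operatorname{Sk}(Y)$.

A *model* is a closed set of size $\kappa$. A *comparison set* is a closed set $K$ with $[K]^{\le\kappa}\subseteq\operatorname{Sk}(K)$. Let $\mathcal Y$ be the family of comparison sets.

We have $\lambda\in\mathcal Y\subseteq\mathcal K$, and $\mathcal Y$ is closed under finite intersections by (F2). Every $K\in\mathcal Y$ includes $\kappa^+$, since otherwise $\delta_K\in[K]^{\le\kappa}$ and so $\delta_K\in K$. Thus if $N$ is a model and $K\in\mathcal Y$, then $N\cap K$ is a model of the same height.

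**(F4)** If $X$ is closed, $y\in\operatorname{Sk}(X)\cap[\lambda]^{\le\kappa}$ and $K\in\mathcal Y$, then $y\cap K\in\operatorname{Sk}(X\cap K)$.

Indeed, the set of traces of $\mathcal K$ on $y$ belongs to $\operatorname{Sk}(X)$. So $y\cap K\in\operatorname{Sk}(X)$ by Lemma 2.1 and (F1). Also $y\cap K\in\operatorname{Sk}(K)$, and (F2) applies.

For a model $M$ put
$$\mathcal T_M=\{e_M^{-1}[K]:K\in\mathcal Y\},\qquad \mathcal S_M=\{e_M^{-1}[y]:y\in\operatorname{Sk}(M)\cap[\lambda]^{\le\kappa}\},$$
$$t(M)=(\delta_M,\ \operatorname{otp}(M),\ \operatorname{tp}(e_M),\ \mathcal T_M,\ \mathcal S_M).$$
By Lemma 2.1, $t(M)\in H(\kappa^+)$. By (F1), if $X$ is closed and $t(M)\in\operatorname{Sk}(X)$, then $\mathcal T_M\cup\mathcal S_M\subseteq\operatorname{Sk}(X)$.

**Definition 3.1.** A set $A$ of models is *adequate* if for all $M,N\in A$:

- **(A1)** if $\delta_M\le\delta_N$, then $M\cap N=M\cap K$ for some $K\in\mathcal Y$;
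- **(A2)** if $\delta_M<\delta_N$, then $M\cap N\in\operatorname{Sk}(N)$;
- **(A3)** if $\delta_M<\delta_N$, then $t(M)\in\operatorname{Sk}(N)$.

When $\kappa=\omega$ and $\lambda=\omega_2$, comparison sets are ordinals, and $K$ plays the role of Krueger's comparison point $\beta_{M,N}$.

**Lemma 3.2.** Let $L,N$ be models, let $K\in\mathcal Y$, and put $N'=N\cap K$.

(a) If $\{L,N\}$ is adequate, so is $\{L,N'\}$.

(b) Suppose that $\{L,N'\}$ is adequate, that $L\cap N\subseteq K$, and that $t(N)\in\operatorname{Sk}(L)$ if $\delta_N<\delta_L$. Then $\{L,N\}$ is adequate.

*Proof.* Recall that $\delta_{N'}=\delta_N$.

(a) If $L\cap N=L\cap K'$, then $L\cap N'=L\cap(K\cap K')$. If $L\cap N=N\cap K'$, then $L\cap N'=N'\cap K'$. This gives (A1). Clause (A2) follows from (F4) applied to $y=L\cap N$.

If $\delta_L<\delta_N$, then (A3) follows from (F3). Suppose $\delta_N<\delta_L$. Then $t(N)$ and $u=e_N^{-1}[K]$ belong to $\operatorname{Sk}(L)$. We have $e_{N'}=e_N\circ e_u$, and
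$$\mathcal T_{N'}=\{e_u^{-1}[v]:v\in\mathcal T_N\},\qquad \mathcal S_{N'}=\{e_u^{-1}[v]:v\in\mathcal S_N,\ v\subseteq u\}.$$
The second equation uses (F2) and $[K]^{\le\kappa}\subseteq\operatorname{Sk}(K)$. So $t(N')$ is definable from $t(N)$ and $u$, and belongs to $\operatorname{Sk}(L)$.

(b) We have $L\cap N=L\cap N'$. Since $N'\cap K'=N\cap(K\cap K')$ for any $K'\in\mathcal Y$, clause (A1) transfers from $N'$ to $N$. Clauses (A2) and (A3) follow from $\operatorname{Sk}(N')\subseteq\operatorname{Sk}(N)$ and the assumption on $t(N)$. ∎

Applying (a) twice shows that an adequate set stays adequate when we add any models $N\cap K$, with $N$ in the set and $K\in\mathcal Y$.

### Amalgamation

Fix a large regular $\chi$. Consider $Q\prec H(\chi)$ with $\kappa\cup\{\mathfrak H\}\subseteq Q$. We say that $Q$ is

- *of the first kind* if $|Q|=\kappa$ and ${}^{<\kappa}Q\subseteq Q$;
- *of the second kind* if $|Q|=\kappa^+$ and ${}^{\kappa}Q\subseteq Q$.

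By (H1), every element of $H(\chi)$ belongs to some $Q$ of each kind. Everything we define from $\mathfrak H$, such as $\operatorname{Sk}$, $\mathcal Y$, $t$ and the posets below, belongs to $Q$. Members of $Q$ of size at most $\kappa$ are subsets of $Q$. Using the bijection $U\to\lambda$, we get:

**(F5)** $X=Q\cap\lambda$ is closed, $\operatorname{Sk}(X)\subseteq Q$, and $Q\cap U=\operatorname{Sk}(X)\cap U$.

So if $Q$ is of the first kind, $Q\cap\lambda$ is a model. If $Q$ is of the second kind, then $Q\cap\lambda\in\mathcal Y$ and $H(\kappa^+)\subseteq Q$.

**Lemma 3.3.** Let $Q$ be of the first kind, let $M=Q\cap\lambda$, and let $L\in Q$ be a model. If $\{M,N\}$ is adequate and $\delta_M\le\delta_N$, then $\{L,N\}$ is adequate. In particular, $\{L,M\}$ is adequate.

*Proof.* We have $L\in\operatorname{Sk}(M)$, $L\subseteq M$ and $\delta_L<\delta_M$. Write $M\cap N=M\cap K$ with $K\in\mathcal Y$. By (F4),
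$$L\cap N=L\cap K\in\operatorname{Sk}(M\cap K)\subseteq\operatorname{Sk}(N).$$
Finally, $t(L)\in Q\cap H(\kappa^+)\subseteq\operatorname{Sk}(N)$ by (F5) and (F3). ∎

Let $A$ be a small adequate set. Say that $Q$ is *admissible for $A$* if it is of the second kind, or it is of the first kind and $Q\cap\lambda\in A$. Call $N\in A$ *low* if $\delta_N\in Q$. For every low $N$,
$$N\cap Q\in Q,\qquad t(N)\in Q,\qquad N\cap Q=N\cap K\ \text{ for some }K\in\mathcal Y. \tag{1}$$
For the first kind this is adequacy. For the second kind it follows from the closure of $Q$, with $K=Q\cap\lambda$. Put
$$A|Q=\{N\cap Q:N\in A\text{ is low}\}.$$
Then $A|Q\in Q$, and $A\cup(A|Q)$ is adequate by Lemma 3.2(a).

**Proposition 3.4.** Let $Q$ be admissible for $A$. Let $B\in Q$ be a small set of models such that

(i) $B\cup(A|Q)$ is adequate;

(ii) for every low $N\in A$ there is $\bar N\in B$ with $t(\bar N)=t(N)$.

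Then $A\cup B$ is adequate.

*Proof.* Let $L\in B$ and $N\in A$. Then $L\in Q$ and $L\subseteq Q$. If $N$ is not low, apply Lemma 3.3.

If $N$ is low, take $K$ as in (1). The pair $\{L,N\cap K\}$ is adequate by (i), and $L\cap N\subseteq Q\cap N\subseteq K$. If $\delta_N<\delta_L$, then $t(N)=t(\bar N)\in\operatorname{Sk}(L)$, because $B$ is adequate and $\delta_{\bar N}=\delta_N$. So Lemma 3.2(b) applies. ∎

**Proof of Theorem A.** Adequacy is a property of pairs. So the union of a small directed family of conditions is a condition.

Clauses (i) and (ii) are statements about $B$ with parameters in $Q$, and they are true of $B=A$. We use this twice.

Let $Q$ be of the first kind and $M=Q\cap\lambda$. By Lemma 3.3, $M$ can be added to any condition in $Q$. Let $A$ be any condition containing $M$. By elementarity, some condition $B_0\in Q$ satisfies (i) and (ii). Every condition in $Q$ that includes $B_0\cup(A|Q)$ also satisfies them, so it is compatible with $A$. Hence every dense subset of the conditions in $Q$ is predense below $\{M\}$. That is, $\{M\}$ is strongly $Q$-generic.

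Suppose $\mathcal I$ is an antichain of size $\kappa^{++}$. Take $Q$ of the second kind with $\mathcal I\in Q$, and take $A\in\mathcal I\setminus Q$. By elementarity, some $B\in\mathcal I\cap Q$ satisfies (i) and (ii). Then $A$ and $B$ are distinct and compatible, a contradiction. ∎

## 4. The forcing for Theorem B

A *chart* is either a model or a singleton $\{\alpha\}$ with $\alpha<\lambda$. A singleton $x$ is given height $\delta_x=0$.

**Definition 4.1.** A condition in $\mathbb P$ is a tuple $p=(A,a,d,\langle g_\xi:\xi\in d\rangle,\Phi)$ satisfying (P1)–(P3) below. The *charts of $p$* are the members of $A$ and the singletons $\{\alpha\}$ with $\alpha\in a$.

- **(P1)** $A$ is a small adequate set. The sets $a\subseteq\lambda$ and $d\subseteq\kappa^+$ are small. $\Phi$ is a small set of formulas with parameters from $a$, all true in $\mathfrak A$.
- **(P2)** For $\xi\in d$, $g_\xi$ is a function into $\kappa^+$ whose domain is the union of the charts of $p$ of height at most $\xi$. It is elementary on each $N\in A$ with $\delta_N\le\xi$.
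- **(P3)** If $x$ is a chart of $p$, $\xi\in d$, $L\in A$ and $\delta_x\le\xi<\delta_L$, then $g_\xi\circ e_x\in\operatorname{Sk}(L)$.

A map $g$ *respects* $\Phi$ if $\mathfrak A\models\varphi(g(\alpha_1),\dots,g(\alpha_n))$ for every $\varphi(\alpha_1,\dots,\alpha_n)\in\Phi$. We put $r\le p$ if

- $A_r\supseteq A_p$, $a_r\supseteq a_p$, $d_r\supseteq d_p$ and $\Phi_r\supseteq\Phi_p$;
- $g^r_\xi\supseteq g^p_\xi$ for $\xi\in d_p$;
- $g_\xi^r$ respects $\Phi_p$ for $\xi\in d_r\setminus d_p$.

We call the functions $g_\xi\circ e_x$, for charts $x$ of $p$ with $\delta_x\le\xi$, the *codes of $p$ at $\xi$*. They belong to $H(\kappa^+)$. For $\kappa=\omega$, the functions $g_\xi$ are therefore specified by finitely many countable ordinals attached to the charts.

The relation $\le$ is transitive, and $|\mathbb P|=\lambda$. The coordinatewise union of a small directed family is a lower bound for it, since each instance of the requirements can be checked in one member of the family. So $\mathbb P$ is ${<}\kappa$-directed closed.

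**Lemma 4.2.** Let $p\in\mathbb P$, $M,L\in A_p$ and $\xi\in d_p$, with $\delta_M\le\xi<\delta_L$. If $h\in\operatorname{Sk}(M)\cap{}^{<\kappa^+}\lambda$, then $g^p_\xi\circ h\in\operatorname{Sk}(L)$.

*Proof.* Let $y=\operatorname{ran}(h)$, $v=e_M^{-1}[y]$ and $k=e_y^{-1}\circ h$. Then $v\in\mathcal S_M\subseteq\operatorname{Sk}(L)$ by (A3), and $k\in\operatorname{Sk}(M)\cap H(\kappa^+)\subseteq\operatorname{Sk}(L)$. By (P3),
$$g_\xi^p\circ h=(g_\xi^p\circ e_M)\circ e_v\circ k\in\operatorname{Sk}(L).\qquad∎$$

Fix a function $c:\kappa^+\to\kappa^+$ that takes each value unboundedly often.

**Lemma 4.3.** Let $p\in\mathbb P$.

(a) If $Q$ is of the first kind and $p\in Q$, then adding $Q\cap\lambda$ to $A_p$ gives an extension of $p$.

(b) For each $\alpha<\lambda$ there is $r\le p$ with $\alpha\in a_r$. For each formula with parameters that is true in $\mathfrak A$, there is $r\le p$ with that formula in $\Phi_r$.

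(c) For $\alpha\in a_p$ and $\zeta<\kappa^+$ there are $r\le p$ and $\xi\in d_r$ with $\xi>\zeta$ and $g^r_\xi(\alpha)=c(\xi)$.

*Proof.* (a) Adequacy follows from Lemma 3.3. The new model has height above every member of $d_p$, so no domain changes. All codes of $p$ lie in $Q\cap H(\kappa^+)$, so (P3) holds by (F5).

(b) Add $\alpha$ to $a_p$, and set $g_\xi(\alpha)=0$ wherever it was undefined. Suppose $\xi\in d_p$, $L\in A_p$ and $\xi<\delta_L$. Then $g_\xi(\alpha)$ is either $0$ or a value of a code in $\operatorname{Sk}(L)$. So it belongs to $L$, and (P3) holds. A true formula can be added to $\Phi$ once its parameters are in $a$.

(c) By $(*)$, take an elementary map $g$ from the union of all charts of $p$ into $\kappa^+$. Choose $\xi>\zeta$ above $d_p$ and above all heights in $A_p$, with $c(\xi)=g(\alpha)$. Add $\xi$ to $d_p$ and put $g_\xi=g$. Clause (P3) is vacuous at $\xi$, and $g$ respects $\Phi_p$. ∎

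## 5. Proof of Theorem B

### Reflecting a condition

Fix $p\in\mathbb P$ and $Q$ admissible for $A_p$. Call a chart $x$ of $p$ *low* if $\delta_x\in Q$. In particular, every singleton chart is low, whether or not its element belongs to $Q$. Enumerate the low charts as $\langle x_i:i<\tau\rangle$, where $\tau<\kappa$. Put
$$e_i=e_{x_i},\qquad e_i^Q=\{(u,\alpha)\in e_i:\alpha\in Q\},\qquad E_{ij}=\{(u,v):e_i(u)=e_j(v)\},$$
and let $d^0=d_p\cap Q$. If $\xi\in d^0$, every chart of $p$ of height at most $\xi$ is low.

**Lemma 5.1.** The following belong to $Q$: each $\operatorname{otp}(x_i)$, each $t(x_i)$ where $x_i$ is a model, each $e_i^Q$, each $E_{ij}$, and each code of $p$ at a member of $d^0$.

*Proof.* The order types and the $t(x_i)$ belong to $Q$ by (1). Hence $\mathcal T_N\cup\mathcal S_N\subseteq Q$ for every low model $N$.

If $x_i$ is a singleton, then $e_i^Q$ is a finite subset of $Q$. If $x_i=N$ is a model, take $K$ as in (1). Then $e_i^Q$ is the order isomorphism from $e_N^{-1}[K]\in\mathcal T_N$ onto $N\cap Q$, and both sets belong to $Q$.

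If $x_i$ or $x_j$ is a singleton, then $E_{ij}$ has at most one element, which is a pair of ordinals in $Q$. Suppose $x_i=N$ and $x_j=N'$ are models. The set $e_N^{-1}[N\cap N']$ lies in $\mathcal T_N$ if $\delta_N\le\delta_{N'}$, by (A1). Otherwise it lies in $\mathcal S_N$, by (A2). So it belongs to $Q$, and by symmetry so does $e_{N'}^{-1}[N\cap N']$. The relation $E_{ij}$ is the order isomorphism between these two sets.

The codes belong to $Q$ by (P3) if $Q$ is of the first kind, and because $H(\kappa^+)\subseteq Q$ otherwise. ∎

Say that $q\in\mathbb P$ *resembles $p$* if it has charts $\langle\bar x_i:i<\tau\rangle$ such that:

- **(R1)** $\bar x_i$ is a model if and only if $x_i$ is, and in that case $t(\bar x_i)=t(x_i)$. In all cases $e_i^Q\subseteq e_{\bar x_i}$.
- **(R2)** $d^0\subseteq d_q$. For $\xi\in d^0$, every chart of $q$ of height at most $\xi$ is some $\bar x_i$, and $g_\xi^q\circ e_{\bar x_i}=g_\xi^p\circ e_i$ whenever $\delta_{x_i}\le\xi$.
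- **(R3)** $A_q\cup(A_p|Q)$ is adequate.

By Lemma 5.1 and the closure of $Q$ under small sequences, this is a property of $q$ with parameters in $Q$. The condition $p$ itself has this property.

**Lemma 5.2.** Suppose $q\in Q$ resembles $p$. Then $A_p\cup A_q$ is adequate. For each $\xi\in d^0$, the union $g_\xi^p\cup g_\xi^q$ is a function, and it satisfies (P2) and (P3) with respect to $A_p\cup A_q$ and $a_p\cup a_q$.

*Proof.* Adequacy follows from (R1), (R3) and Proposition 3.4.

Let $\alpha$ be in the domains of both $g_\xi^p$ and $g^q_\xi$. Then $\alpha\in Q$, and $\alpha=e_i(u)$ for some $u$ and some $i$ with $\delta_{x_i}\le\xi$. By (R1), $\alpha=e_{\bar x_i}(u)$. By (R2), $g_\xi^q(\alpha)=g_\xi^p(\alpha)$. So the union is a function, and (P2) follows.

By (R2), $p$ and $q$ have the same set of codes at $\xi$. So (P3) for $p$ handles $L\in A_p$, and (P3) for $q$ handles $L\in A_q$. ∎

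### The chain condition

**Proposition 5.3.** $\mathbb P$ is $\kappa^{++}$-c.c.

*Proof.* Suppose $\mathcal I$ is an antichain of size $\kappa^{++}$. Take $Q$ of the second kind with $\mathcal I\in Q$, and take $p\in\mathcal I\setminus Q$. Here $d^0=d_p\in Q$. By elementarity, some $q\in\mathcal I\cap Q$ resembles $p$ and has $d_q=d_p$.

By Lemma 5.2, the coordinatewise union of $p$ and $q$ is a condition. It extends both, because $d_p=d_q$. This is a contradiction. ∎

### Properness

**Proposition 5.4.** Let $Q$ be of the first kind and $M=Q\cap\lambda$. Every condition $p_0$ with $M\in A_{p_0}$ is $(Q,\mathbb P)$-generic.

*Proof.* Let $D\in Q$ be dense and let $p\le p_0$. Extending $p$, we may assume $p\in D$. We must find a member of $D\cap Q$ compatible with $p$. Use the notation above for $p$ and $Q$, and put $W=\bigcup_{i<\tau}x_i$. Note that $a_p\subseteq W$.

**Step 1: reflect the low charts.** We find $\sigma:W\to M$ such that

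- $\sigma$ is the identity on $W\cap M$;
- $\sigma$ is elementary on each low model and respects $\Phi_p$;
- the sequence of functions $h_i=\sigma\circ e_i$ belongs to $Q$.

Consider the following requirements on a sequence of functions $h_i:\operatorname{otp}(x_i)\to\lambda$, for $i<\tau$.

1. $e_i^Q\subseteq h_i$.
2. $h_i(u)=h_j(v)$ whenever $(u,v)\in E_{ij}$.
3. $\operatorname{tp}(h_i)=\operatorname{tp}(e_i)$ whenever $x_i$ is a model.
4. $\mathfrak A\models\varphi(h_{i_1}(0),\dots,h_{i_n}(0))$ whenever $\varphi(\alpha_1,\dots,\alpha_n)\in\Phi_p$ and $x_{i_k}=\{\alpha_k\}$ for each $k$.

The parameters of requirements 1–3 are in $Q$ by Lemma 5.1. Requirement 4 uses only $\mathfrak A$ and a small set of tuples $(\varphi,i_1,\dots,i_n)$, and these are also in $Q$. The sequence $\langle e_i:i<\tau\rangle$ satisfies all four requirements. So some sequence $\langle h_i:i<\tau\rangle\in Q$ satisfies them.

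Define $\sigma(e_i(u))=h_i(u)$. This is well defined by requirement 2, and it has the desired properties by requirements 1, 3 and 4. By (F5), each $h_i$ belongs to $\operatorname{Sk}(M)$.

**Step 2: reflect the condition.** By elementarity, there are $q\in D\cap Q$ resembling $p$ and $\bar M\in A_q$ such that
$$h_i\in\operatorname{Sk}(\bar M)\ \text{ and }\ \delta_{x_i}<\delta_{\bar M}\quad\text{for all }i<\tau,\qquad d_q\cap\delta_{\bar M}=d^0. \tag{2}$$
Indeed, the parameters are in $Q$, and $p$ and $M$ witness the statement in $H(\chi)$. By (2), $\operatorname{ran}(\sigma)\subseteq\bar M$. Since $d_q\subseteq Q$, we have $d_p\cap d_q=d^0$.

**Step 3: amalgamate.** Let $A_r,a_r,d_r,\Phi_r$ be the unions of the corresponding parts of $p$ and $q$. Then (P1) holds by Lemma 5.2. We define $g^r_\xi$ and check (P2) and (P3) in three cases.

*Case 1: $\xi\in d^0$.* Put $g_\xi^r=g_\xi^p\cup g_\xi^q$ and apply Lemma 5.2.

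*Case 2: $\xi\in d_p\setminus d^0$.* Then $\delta_M\le\xi$. Put $g_\xi^r=g_\xi^p$.

Every chart of $q$ is a subset of $M$, and $g_\xi^p$ is elementary on $M$. So (P2) holds, and $g_\xi^r$ respects $\Phi_q$.

For (P3), let $L\in A_r$ have height above $\xi$. Then $L\in A_p$. The charts of $p$ are handled by (P3) for $p$. If $y$ is a chart of $q$, then $e_y\in\operatorname{Sk}(M)$, so $g_\xi^p\circ e_y\in\operatorname{Sk}(L)$ by Lemma 4.2.

*Case 3: $\xi\in d_q\setminus d^0$.* Then $\delta_{\bar M}\le\xi<\delta_M$. By (2), the charts of $p$ of height at most $\xi$ are exactly the low charts. Put
$$g_\xi^r=g_\xi^q\cup(g_\xi^q\circ\sigma).$$
The composition is defined on all of $W$, because $\operatorname{ran}(\sigma)\subseteq\bar M\subseteq\operatorname{dom}(g_\xi^q)$. The union is a function, because $\operatorname{dom}(g_\xi^q)\subseteq M$ and $\sigma$ is the identity on $W\cap M$. Its domain is the one required by (P2).

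The map $g_\xi^q$ is elementary on $\bar M$. So by Step 1, $g_\xi^r$ is elementary on each low model of $p$ and respects $\Phi_p$. On the models of $q$ of height at most $\xi$, it agrees with $g_\xi^q$. This proves (P2).

For (P3), let $L\in A_r$ have height above $\xi$. The codes of $r$ at $\xi$ are the codes of $q$ at $\xi$, together with the functions $g^q_\xi\circ h_i$.

- If $L\in A_p$, then $L$ is not low, so $\delta_L\ge\delta_M$. All these codes lie in $Q\cap H(\kappa^+)$, which is included in $\operatorname{Sk}(L)$.
- If $L\in A_q$, the codes of $q$ lie in $\operatorname{Sk}(L)$ by (P3) for $q$. The functions $g_\xi^q\circ h_i$ lie in $\operatorname{Sk}(L)$ by Lemma 4.2, applied to $q$ and $\bar M$.

So $r$ is a condition. The members of $d_r\setminus d_p$ fall under Case 3, where $\Phi_p$ is respected. The members of $d_r\setminus d_q$ fall under Case 2, where $\Phi_q$ is respected. Hence $r\le p$ and $r\le q$. ∎

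### The generic maps

By Lemma 4.3(a) and Proposition 5.4, $\mathbb P$ is $\kappa$-proper. So every set of at most $\kappa$ ordinals in the extension is covered by a ground-model set of size $\kappa$. Together with ${<}\kappa$-closure and Proposition 5.3, this shows that all cofinalities are preserved.

Let $G$ be generic and let $d_G=\bigcup_{p\in G}d_p$. For $\xi\in d_G$ put
$$g_\xi=\bigcup\{g_\xi^p:p\in G,\ \xi\in d_p\},\qquad c_\xi=c(\xi).$$
By Lemma 4.3(b), each $g_\xi$ is a function with domain $\lambda$. By Lemma 4.3(c), $d_G$ is unbounded in $\kappa^+$ and conclusion 3 holds.

Given $\xi\in d_G$, Lemma 4.3(a) yields $p\in G$ with $\xi\in d_p$ and a model $L\in A_p$ of height above $\xi$. By (P3), $\operatorname{ran}(g_\xi^r)\subseteq\delta_L$ for every $r\le p$. So $\operatorname{ran}(g_\xi)\subseteq\delta_L$, which gives conclusion 1.

If $\varphi(\alpha_1,\dots,\alpha_n)$ is true in $\mathfrak A$, it belongs to $\Phi_p$ for some $p\in G$. Every $g_\xi$ with $\xi\in d_G\setminus d_p$ preserves it, and $d_p$ is small. This gives conclusion 2.

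Reindexing $d_G$ by $\kappa^+$ completes the proof of Theorem B. ∎

## 6. The corollaries

**Proof of Corollary C.** Enlarge $\mathbb B$ so that it has size $\lambda$ and contains a strictly increasing sequence $\langle b_\alpha:\alpha<\lambda\rangle$. Identify its universe with $\lambda$. Apply Theorem B to the structure that carries both the operations of $\mathbb B$ and the ordinal ordering of $\lambda$.

For part 1, put
$$f_\alpha(\xi)=\operatorname{otp}\bigl(\operatorname{ran}(g_\xi)\cap g_\xi(\alpha)\bigr)<\kappa^+.$$
If $\alpha<\beta$, then $g_\xi(\alpha)<g_\xi(\beta)$ for all $\xi$ outside a small set. For those $\xi$ we have $f_\alpha(\xi)<f_\beta(\xi)$.

For part 2, choose ultrafilters $\mathcal U_\xi$ on $\mathbb B$ such that $c_\xi\in\mathcal U_\xi$ whenever $c_\xi\ne0_{\mathbb B}$. Put
$$X_b=\{\xi<\kappa^+:g_\xi(b)\in\mathcal U_\xi\}.$$
For fixed $b$ and $b'$, the equations $g_\xi(b\wedge b')=g_\xi(b)\wedge g_\xi(b')$ and $g_\xi(\neg b)=\neg g_\xi(b)$ hold outside a small set. So $b\mapsto X_b$ induces a homomorphism into $\mathcal P(\kappa^+)/[\kappa^+]^{<\kappa}$. If $b\ne0_{\mathbb B}$, conclusions 2 and 3 of Theorem B give $\kappa^+$ many $\xi$ with $g_\xi(b)=c_\xi\ne0_{\mathbb B}$. So $|X_b|=\kappa^+$, and the homomorphism is injective.

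For part 3, use $\langle X_{b_\alpha}:\alpha<\lambda\rangle$. ∎

Composing each $g_\xi$ with an injection of its range into $\kappa$ also gives $\lambda$ functions $\kappa^+\to\kappa$, any two of which agree only on a small set. For $\kappa=\omega$ this recovers Zapletal's consistency result.

If $\lambda^{\kappa^+}=\lambda$ in the ground model, counting nice names gives $2^{\kappa^+}=\lambda$ in the extension. The chains then have the largest possible cardinality.

**Proof of Corollary D.** By Laver's theorem [11], we may first make the supercompactness of $\kappa$ indestructible under ${<}\kappa$-directed closed forcing. Then force $2^\kappa=\kappa^+$ with $\operatorname{Add}(\kappa^+,1)$. Now (H1) holds for $\lambda=\kappa^{+n}$, and (H2) is vacuous. Force as in Corollary C.

The last two steps together are ${<}\kappa$-directed closed, so $\kappa$ is still measurable. Prikry forcing now gives $\kappa$ cofinality $\omega$ and preserves all cardinals [4]. The chain therefore remains a $\kappa$-strong chain of functions on $\kappa^+$ of length $\kappa^{+n}$. ∎
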